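\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal C}\newcommand{\mj}{\mathcal J}\newcommand{\mz}{\mathcal Z}
\newcommand{\mo}{\mathcal O}\newcommand{\mm}{\mathcal M}\newcommand{\fm}{\mathfrak m}
\newcommand{\bc}{\mathbb C}\newcommand{\bq}{\mathbb Q}\newcommand{\bz}{\mathbb Z}
\newcommand{\p}{\mathbb P}\newcommand{\X}{\mathbb X}\newcommand{\Y}{\mathbb Y}
\newcommand{\G}{\mathbb G}\newcommand{\ee}{\mathrm e}
\newcommand{\sD}{\mathsf D}\newcommand{\sF}{\mathsf F}\newcommand{\sH}{\mathsf H}
\newcommand{\Cor}{\operatorname{Cor}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\br}[1]{\langle #1\rangle}

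\begin{document}
\title{Lefschetz operator and Eisenstein series on compactified Jacobians.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mc\to B$ be a family of complex integral curves with planar singularities whose compactified Jacobian $\mj$ is smooth. On a single fiber the Lefschetz filtration of the theta divisor $\Theta$ is opposite to the perverse filtration, but on $\mj$ this can fail. We compute the failure and show that it is given by constant terms of modular forms. We construct an $sl_2$-triple $(e,h,f)$ of relative Chow correspondences which splits the perverse filtration, and we prove that fiberwise quantum multiplication by $\Theta$ equals $e+\sum_{k\geq4}G_k(q)A_k$. Here $G_k$ is the Eisenstein series of weight $k$, and $A_k$ is the component of weight $2-k$ of one explicit cycle supported on the singular fibers. This cycle is the only obstruction to oppositeness. It vanishes for Lagrangian families, which gives a Lefschetz decomposition of their relative Chow motives.
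\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}
\subsection{The two filtrations in a family.}
Let $\pi:\mc\to B$ be a flat projective family of integral curves of arithmetic genus $g\geq1$ with planar singularities, over a smooth connected quasi-projective complex variety. Let $\rho:\mj\to B$ be the compactified Jacobian of some degree $d$, and assume that $\mj$ is smooth. Fix a relatively ample $\bq$-divisor $a$ on $\mc$ of degree one on the fibers. Let $\theta\in CH^1(\mj)$ be the class which equals $-\frac12\pi_*\big((c_1(F)-da)^2\big)$ on the locus of line bundles $F$. We put
\[\Theta:=\theta-\tfrac1{24}\Delta,\]
where $\Delta$ is the discriminant divisor, pulled back from a versal family.

For a subvariety $Y\subset B$, the space $H=H^*(\rho^{-1}Y)$ has two filtrations. The perverse truncations of $R\rho_*\bq$ give the \emph{perverse filtration} $P_{\leq0}\subset\cdots\subset P_{\leq 2g}=H$. The nilpotent operator $\Theta$ has a monodromy filtration $W_\bullet$ centered at $g$ (\cite[1.6.1]{Del}), called the \emph{Lefschetz filtration}. They are \emph{opposite} if $H=P_{\leq i}\oplus W_{2g-1-i}$ for all $i$.

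Maulik--Yun \cite[Conjecture 2.17]{MY} conjectured that they are opposite when $Y$ is a point. This is the subject of Yuan's paper \cite{Yuan}, which is our starting point. Another proof is given by Maulik--Shen--Yin \cite{MSY2}.

Less is known for $Y=B$. For abelian schemes, K\"unnemann \cite{Kun} completed the theta divisor to an $sl_2$-triple of Chow correspondences. Bae--Maulik--Shen--Yin \cite{BMSY} did this in cohomology for linear systems of integral curves on $K3$ surfaces, and conjectured a lift to Chow groups. They also found nodal families, in every genus $g\geq2$, where no relatively ample class has vanishing $(g+1)$-st power. For those families the two filtrations are not opposite. When $\rho$ is Lagrangian, $R\rho_*\bq$ has a multiplicative decomposition \cite{MSY2}. For general families a motivic decomposition is constructed in \cite{MSY1}, but its interaction with $\Theta$ is described only up to terms of lower perversity. In torus rank one, boundary corrections to the weight decomposition are computed in \cite{BFIM}.

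\subsection{The quantum product.}
The singular fibers of $\rho$ contain rational curves. Let $\overline M_{0,2}(\mj/B,n)$ be the space of two-pointed genus zero stable maps of $\theta$-degree $n$ to the fibers, and put
\[I_n:=\mathrm{ev}_*[\overline M_{0,2}(\mj/B,n)]^{vir}\in CH_{\dim\mj-1}(\mj\times_B\mj).\]
Fiberwise quantum multiplication by $\Theta$ is the relative correspondence
\[\Theta*\ :=\ \Theta+\sum_{n\geq1}nI_nq^n .\]
For elliptic fibrations, Oberdieck--Pixton \cite{OP} conjecture that series of this kind are quasi-modular. Smooth families of abelian varieties are studied in \cite{Ob}.

Let $\Sigma\subset\mc$ be the set of singular points of the fibers. Their Zariski tangent planes form a rank two bundle $\mathcal T$ on $\Sigma$, and we put $\hbar:=c_1(\mathcal T)$. For $x\in\Sigma$ the sheaf $\fm_x^{-1}=\mathcal End(\fm_x)$ defines a partial normalization of the curve. The line bundles which become trivial on it form a one-dimensional group $\G_x$. Let $\Lambda\subset\Sigma\times_B\mj\times_B\mj$ be the closure of the set of $(x,L,L')$, where $x$ is a node and $L,L'$ are line bundles in one $\G_x$-orbit. If the family is not versal, $\Lambda$ means the Gysin pullback of this cycle from a versal family. We regard $\hbar\cap\Lambda$ as a class on $\mj\times_B\mj$.

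\subsection{The main result.}
For even $k\geq4$ let
\[G_k(q)=-\frac{\mathrm B_k}{2k}+\sum_{n\geq1}\Big(\sum_{m|n}m^{k-1}\Big)q^n\]
be the Eisenstein series, where $\mathrm B_k$ is the Bernoulli number.

\begin{thm}\label{main}
In the ring $CH_*(\mj\times_B\mj)_\bq$ of relative correspondences there are elements $e,h,f$ of degrees $1,0,-1$, and $A_4,A_6,\dots,A_{2g+2}$ of degree $1$, with the following properties.
\begin{enumerate}
\item $(e,h,f)$ is an $sl_2$-triple, and $h$ is semisimple with eigenvalues $i-g$, $0\leq i\leq 2g$. Its projectors give a decomposition $\bigoplus_i\mathfrak h^i$ of the relative motive of $\mj$ which splits the perverse filtration of $R\rho_*\bq$.
\item $[h,A_k]=(2-k)A_k$, $[f,A_k]=0$ and $\sum_kA_k=\hbar\cap\Lambda$.
\item We have
\[\Theta*\ =\ e+\sum_{k\geq4}G_k(q)A_k.\]
\end{enumerate}
\end{thm}

Thus the component of $\Theta*$ from $\mathfrak h^i$ to $\mathfrak h^{i+2-k}$ is a modular form of weight $k$. The single cycle $\hbar\cap\Lambda$ determines both the cup product and the curve counts:
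\[\Theta=e-\sum_k\frac{\mathrm B_k}{2k}A_k,\qquad nI_n=\sum_k\sum_{m|n}m^{k-1}A_k.\]

\begin{coro}\label{coro1}
Let $Y\subset B$ be a subvariety. The two filtrations on $H^*(\rho^{-1}Y)$ are opposite if and only if $\hbar\cap\Lambda$ acts on this space by zero. This holds when $Y$ is a point.
\end{coro}

\begin{coro}\label{coro2}
Assume that $\mj$ has an algebraic symplectic form, or that $\hbar=0$. The latter holds if the curves lie on a smooth surface with torsion canonical bundle. Then $(\Theta,h,f)$ is an $sl_2$-triple of relative Chow correspondences. In particular $\Theta^{g+1}=0$ in $CH^*(\mj)_\bq$, and $\Theta^i:\mathfrak h^{g-i}\to\mathfrak h^{g+i}(i)$ is an isomorphism.
\end{coro}

\begin{rem}
For a Weierstrass fibration with zero section $o$ and Hodge class $\lambda$ we have $\Theta=o+\lambda/2$, $\Delta=12\lambda$ and $\hbar=5\lambda$. The theorem gives the familiar formula $\Theta*\Theta=60\lambda^2G_4$.
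\end{rem}

\begin{rem}
Corollary \ref{coro2} gives a motivic Lefschetz decomposition of the kind conjectured in \cite[\S3]{BMSY}. We do not prove the compatibility with the Fourier transform or the multiplicativity which are also conjectured there, and we do not treat quantum multiplication by classes other than $\Theta$. The results of \cite{Yuan,MSY2} are not used.
\end{rem}

Our strategy is to work on the Hecke correspondence $\mz=\{F'\subset F\}$, viewed as a family over $\mc$. Twisting by the moving point is a flop of $\mz$, and its logarithm produces the $sl_2$-triple. The space $\mz$ has a second divisor $\ell$. Quantum multiplication by $\ell$ can be computed on nodal curves alone, and it commutes with quantum multiplication by $\theta$. This determines the latter, whatever the singularities are.

Several ideas are borrowed. Operators built from Hecke correspondences appear in \cite{Pol,Ren,HMMS}, and the passage to a logarithm is used in \cite{HMMS}. The reduction of two-point invariants to generic degenerations follows \cite{BMO}, and the use of a rational two-form follows \cite{LL}. The last computation is Krichever's Lax equation for the elliptic Calogero--Moser system \cite{Kri}.

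\subsection{The plan of the paper.}
In \S\ref{s2} we prove a dimension estimate and deduce relations among correspondences on $\mz$. In \S\ref{triple} we construct the $sl_2$-triple, in \S\ref{zero} we compute some components of weight zero, and in \S\ref{proof} we prove the results above. Appendix \ref{appA} recalls correspondences and virtual classes. Appendix \ref{appB} contains the Gromov--Witten computations.

\subsection{Notations and conventions.}\label{NC}
\begin{itemize}
\item Chow groups and cohomology have $\bq$-coefficients.
\item From now on $\mc\to B$ is versal at every point. By \S\ref{appA} this is no loss of generality. Then $\mc$ and all compactified Jacobians are smooth \cite{FGS}. The locus in $B$ where the $\delta$-invariant equals $k$ has pure codimension $k$, and nodal curves are dense in it \cite{DH,Tei}. Its components are the \emph{strata}. A closed subset of $B$ is \emph{thin} if it contains no stratum. The locus of non-nodal curves is thin.
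\item We choose a relatively ample $\mo(1)$ of degree $N$ with $Na=c_1(\mo(1))$ modulo classes from $B$. We require that \'etale locally $\mo(1)=\mo(\mathfrak s_1+\cdots+\mathfrak s_N)$ for sections $\mathfrak s_i$ of $\mc^{sm}=\mc\setminus\Sigma$. This holds if $\mo(1)$ is relatively very ample. Adding a class from $B$ to $a$, we arrange $\pi_*(a^2)=0$.
\item We identify degrees $d$ and $d+N$ by $\mo(1)$, and we let $\mj$ be the disjoint union over all $d\in\bz/N$. The correspondences in Theorem \ref{main} will preserve its components. Let $o$ be the class of the zero section in degree $0$.
\item $\mz$ parametrizes $(x,F'\subset F)$ with $F/F'\cong\bc_x$. The maps $\sigma:\mz\to\mc$ and $p,p':\mz\to\mj$ send this point to $x$, $F$, $F'$. Over $\mc^{sm}$ we have $\mz=\mc\times_B\mj$. This open set is dense in each fiber over $B$ (\cite[\S6]{Ren}), so the fibers of $\sigma$ have dimension $g$.
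\item $\mz$ is smooth. Indeed, near $x$ the sheaf $F$ is the cokernel of a square matrix $\phi$ of functions on a plane, and $\mz$ is given by $v\phi(x)=0$, where $v$ is a nonzero row vector up to scalars. By \cite{FGS}, every first order deformation of $\phi$ comes from a tangent vector to $\mj$, up to changes of coordinates and bases. So these equations have independent differentials.
\item $\Cor(\mj)=CH_*(\mj\times_B\mj)$ and $\Cor(\mz)=CH_*(\mz\times_\mc\mz)$. A class on $\mj$ or $\mz$ is identified with multiplication by it. Classes from $\mc$ are central in $\Cor(\mz)$. For $X\in\Cor(\mz)$ we put
\[\br X:=p_*Xp^*\in\Cor(\mj).\]
\end{itemize}

\section{Some properties of $\mj$ and $\mz$.}\label{s2}
\subsection{A dimension estimate.}
Consider tuples $(x_1,\dots,x_r;z_1,z_2)$ over a point $b\in B$, where $x_i\in C_b$ and $z_j$ lies in $\mj$ or $\mz$. If $z_j\in\mz$ we require $\sigma(z_j)=x_1$. Let $F_j$ be the sheaf $z_j$ or $p(z_j)$. A closed set of tuples is \emph{admissible} if at each of its points $F_1$ and $F_2$ are isomorphic on $C_b^{sm}\setminus\{x_1,\dots,x_r\}$, up to a power of $\mo(1)$. An \emph{admissible class} is a Chow class on such a set.

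The condition is transitive, so admissible classes can be composed, keeping the points $x_i$ as parameters. It is stable under specialization, because a line bundle on a smooth curve over a discrete valuation ring with irreducible closed fiber is trivial once it is trivial on the generic fiber. It holds for two points joined by a chain of rational curves in a fiber, because a line bundle on $C_b^{sm}\times\p^1$ has isomorphic restrictions to all $C_b^{sm}\times\{pt\}$.

\begin{lemma}\label{dim}
An admissible set has dimension at most $\dim\mj+r$. The bound drops by one for each $x_i$ which is confined to $\Sigma$. It drops by one more if the set lies over a thin subset of $B$.
\end{lemma}
\begin{proof}
Fix $b$ with invariant $\delta$, and fix the $x_i$. Let $\nu:\widetilde C\to C_b$ be the normalization. Each $z_j$ moves in a variety of dimension $g$. The map $z_2\mapsto\nu^*F_2/\text{torsion}\in\Pic(\widetilde C)$ is constructible and $\Pic^0(C_b)$-equivariant, so its fibers have dimension at most $\delta$. For given $z_1$, admissibility allows only countably many values of this map. So the pairs $(z_1,z_2)$ depend on at most $g+\delta$ parameters. The point $b$ depends on at most $\dim B-\delta$ parameters, and on one fewer in a thin subset.
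\end{proof}

We call an admissible class \emph{extremal} if its dimension equals the bound which applies to its support. Such a class is a well defined cycle. It is determined by its restriction to the open set where the unconfined $x_i$ are smooth points. If thinness is not used in the bound, we may also restrict to nodal curves. Its components are invariant under the diagonal action of $\Pic^0(\mc/B)$, since their orbits are irreducible and obey the same bound.

\subsection{The flop.}\label{flopsec}
For line bundles $L,M$ on a family of our curves, put
\[(L,M):=\pi_*\big((c_1(L)-a\deg L)(c_1(M)-a\deg M)\big).\]
Then $\theta=-\frac12(F,F)$. We also write $\theta$ for $p^*\theta$, and we define divisor classes
\[\ell:=(F,\mo(x))\ \text{ on }\mz,\qquad\kappa:=-\tfrac12(\mo(x),\mo(x))=a+\tfrac12c_1(\omega_\pi)\ \text{ on }\mc.\]
These formulas make sense outside codimension two, which suffices. On fibers of $\sigma$ the class $\ell$ has the same degree on rational curves as the line bundle $F/F'$. We have
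\begin{equation}\label{push}
\br\kappa=g,\qquad\br\ell=\br{a\ell}=0,\qquad\br{\ell^2}=-2\theta.
\end{equation}
Let $t$ be the birational automorphism $(x,F)\mapsto(x,F(-x))$ of $\mz$. Then
\begin{equation}\label{tpull}
p\circ t=p',\qquad t^*\theta=\theta+\ell+\kappa,\qquad t^*\ell=\ell+2\kappa.
\end{equation}
Let $\tau\in\Cor(\mz)$ be the closure of $\{(tz,z)\}$. It is extremal. Hence it is invertible, and $\tau^n$ is the closure of $\{(t^nz,z)\}$ for all $n\in\bz$. Also $\tau p^*=p'^*$ and $p_*\tau^{-1}=p'_*$.

We describe $t$ over nodal curves. Let $\X$ be the toric surface with rays $(n,1)$, $n\in\bz$, and torus coordinates $w,s$. Its fiber $s=0$ is an infinite chain of lines. Near a curve with $\delta$ nodes, $\mj$ has an analytic covering space which is open in
\[\X^\delta\times(\bc^*)^{g-\delta}\times\bc^{\dim B-\delta}\]
(Mumford's construction, see \cite{Nam,Ale}). On the factor attached to a node $x$, the function $s$ is the smoothing parameter and $\G_x$ scales $w$. Near $x$ the family $\mc$ has equation $x_+x_-=s$. The threefold $\X\times_\bc\bc^2$ has an ordinary double point at each node of the chain, and there $F$ is one of the two non-free maximal Cohen--Macaulay modules of rank one. So we get a covering of $\mz$ near $\sigma^{-1}(x)$ by replacing this factor $\X$ with a periodic small resolution $\Y\to\X\times_\bc\bc^2$.

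The central fiber of $\Y$ is an infinite chain in which two kinds of lines alternate. Along the exceptional lines $F$ is constant; we call them $p$-lines. Along the others $F'$ is constant; we call them $p'$-lines. Their $(\theta,\ell)$-degrees are $(0,1)$ and $(1,-1)$. By (\ref{tpull}), $t$ is the Atiyah flop which turns the $p'$-lines into $p$-lines.

By a \emph{chain} we mean a connected finite union of these lines. Its degree is $(m,1)$ with $m\geq0$, or $(m,-1)$ or $(m,0)$ with $m\geq1$. For each degree take the sum of $c\times c$ over all chains $c$ of that degree, times the diagonal of the other factors. This descends to a cycle on $\mz\times_\mc\mz$ over the nodal curves, and we take its closure. In the three cases we call the result $S_m$, $S_{-m}$ and $T_m$. These cycles lie over $\Sigma$ and are extremal. Put $S:=S_0$.

\begin{lemma}\label{flop}
\begin{enumerate}
\item $\tau\theta\tau^{-1}=\theta+\ell+\kappa$ and $\tau^{-1}\ell\tau=\ell-2\kappa-S$.
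\item $\tau S_m\tau^{-1}=S_{m-1}$ and $\tau T_m\tau^{-1}=T_m$.
\item Let $\xi\in CH^*(\mc)$ and $m\geq1$. If $X$ is $\xi S$ or $S_m+S_{-m}-T_m$, then $p_*X=0$ and $Xp^*=0$. Moreover $\br{\xi S_m}=\br{\xi S_{-m}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first identity follows from $p\circ t=p'$. By (\ref{tpull}), $(\ell+2\kappa)\tau-\tau\ell$ is given by a divisor on the graph which lies over $\Sigma$. So the remaining identities in (1) and (2) compare extremal cycles over $\Sigma$, and we may check them on $\Y$.

The chains are the positive roots of a root system $A_\infty$. The graph of the flop acts on classes of compact curves as the product of the reflections in the flopped lines. So it permutes the chains up to sign. By (\ref{tpull}), $\tau$ changes a degree $(m,k)$ into $(m-k,k)$. This gives (2). The exceptional divisor of the graph is a family of products of a $p$-line with a $p'$-line. It equals $-\tau S$, since $\tau$ takes a $p$-line to minus a $p'$-line. Comparing degrees on its rulings shows that it also equals $(\ell+2\kappa)\tau-\tau\ell$. This gives (1).

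For (3), let $c$ be a chain of degree $(m,-1)$ and let $l,l'$ be the adjacent $p$-lines. The chains with the same $p'$-lines as $c$ are $c$, $c+l$, $c+l'$ and $c+l+l'$. Together they contribute $l\times l'+l'\times l$ to $S_m+S_{-m}-T_m$. All assertions follow because $(\sigma,p)$ contracts the $p$-lines.
\end{proof}

\subsection{The Hecke operators.}
Let $\Gamma_n$ be the closure of the set of $(x';z\otimes\mo(-nx'),z)$, where $x'\in\mc^{sm}$ and $z$ runs through $\mj$ or through $\mz$. For $\xi\in CH^*(\mc)$, we cap $\Gamma_n$ with the pullback of $\xi$ by $x'$ and then forget $x'$. We denote the resulting correspondence by $P_n(\xi)$ on both spaces, and we put $P_n=P_n(1)$. On $\mj$ we have $P_n(\xi)=\br{\xi\tau^n}$.

\begin{lemma}\label{hecke}
\begin{enumerate}
\item The $P_n(\xi)$ commute with one another and with $\tau$, $S$, $p^*$, $p_*$.
\item On $\mz$ we have $[\ell,P_n]=n\big(\tau^n-aP_n-P_n(a)\big)$.
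\item A linear combination of the $P_n(\xi)$ which kills $o$ is zero, both on $\mj$ and on $\mz$.
\item Let $X$ be a $\Pic^0$-invariant admissible cycle on $\mj\times_B\mj$ or $\mz\times_\mc\mz$, and let $N|n$. Then $[X,P_n]$ is represented by an admissible cycle over the same closed subset of $B$ or $\mc$. It is zero if $X$ is extremal.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Keep the points $x'$ as parameters. Each commutator with $\Gamma_n$ is then extremal. It vanishes where the $x'$ are smooth, since there $\Gamma_n$ is the graph of twisting by a line bundle.

(2) Let $\ell_1,\ell_2$ be the two pullbacks of $\ell$ to the normalization of $\Gamma_n$. Where $x'$ is smooth there is a canonical isomorphism of $\bq$-line bundles
\[\ell_2-\ell_1=n\big([x=x']-a(x)-a(x')\big).\]
It extends over the locus where $x'$ is singular and $x$ is smooth. Indeed, locally on $B$ the class $\ell$ is built from the fibers of $F$ at $x$ and at the $\mathfrak s_i$, and the two families of sheaves agree near these points up to a line bundle from the base. The locus where both $x$ and $x'$ are singular has codimension at least two by Lemma \ref{dim}. The divisor $x=x'$ gives $\tau^n$.

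(3) Let $\mu$ be the closure of the set of $(L,z,z\otimes L)$ with $L\in\mj$ a line bundle. Intersecting $\mu$ with a class $v$ on the first factor gives a correspondence $\mu(v)$ on $\mj$ or $\mz$. We claim $P_n(\xi)=\mu(P_n(\xi)o)$. Before capping with $\xi$ and forgetting $x'$, both sides are extremal, and they agree where $x'$ is smooth.

(4) The commutator of $X$ with $\Gamma_n$ vanishes where $x'$ is smooth. So it is supported where $x'\in\Sigma$, and it stays admissible when we forget $x'$. Its dimension is $\dim X+1$.
\end{proof}

We shall use the Kleinecke--Shirokov lemma: if $X'$ is nilpotent and commutes with $[X,X']$, then $[X,X']$ is nilpotent. It follows from $\ad(X')^k(X^k)=k![X',X]^k$.

\begin{prop}\label{log}
The correspondence $\tau^N$ is unipotent. Put
\[\partial:=\tfrac1N\log\tau^N,\qquad\zeta:=\tau\ee^{-\partial},\qquad\sD:=[\partial,-].\]
Then $\zeta$ is a polynomial in $P_1(a)$, and it commutes with $\theta$, $\ell$ and $S$.
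\end{prop}
\begin{proof}
$P_1$ has degree $-1$, so it is nilpotent. By Lemma \ref{hecke} (1), (2) and the Kleinecke--Shirokov lemma, $\tau-P_1(a)$ is nilpotent.

If $\mo(1)=\mo(\mathfrak s)$ for one section, then $P_1(a)-1$ is a multiple of $P_1$ by a class from $B$. So $\tau$ is unipotent in this case. In general we apply this to each $\mathfrak s_i$. Over an \'etale cover of $B$, it shows that $\tau^N$ is a product of $N$ commuting unipotent elements. Stratify $B$ so that the cover is finite over each piece. Then $\tau^N-1$ acts nilpotently on the Chow groups of $\mz\times_\mc\mz$ over each piece. By the localization sequence it is nilpotent.

Now $\zeta^N=1$, and $\zeta$ is the semisimple part of both $\tau$ and $P_1(a)$. So it is a polynomial in $P_1(a)$, and it commutes with $S$. By Lemma \ref{flop} (1),
\[(\Ad\tau-2+\Ad\tau^{-1})\theta=S+2\kappa.\]
Let $\theta'$ be the difference between $\theta$ and its average under $\Ad\zeta$. Then $(\Ad\tau-1)^2\theta'=0$, so $\Ad\zeta$ fixes $\theta'$. Hence $\theta'=0$. Thus $\zeta$ commutes with $\theta$, and therefore with $\ell$.
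\end{proof}

The same polynomial in $P_1(a)$ defines $\zeta$ on $\mj$. It commutes with $p^*$ and $p_*$, and it satisfies $\zeta^N=1$ because $\br a=1$. We define
\[E:=\frac{4\sinh^2(\sD/2)}{\sD^2}\,\theta,\qquad y:=\sD E.\]
Power series in $\sD$ make sense since $\partial$ is nilpotent. Lemma \ref{flop} now reads
\begin{equation}\label{rel}
\sD y=S+2\kappa,\qquad\ell+\kappa=\frac{\sD}{1-\ee^{-\sD}}\,y,\qquad S_m=\ee^{-m\sD}S.
\end{equation}
In particular there are odd power series $o_1(\sD)=\sD/12+\cdots$ and $o_2(\sD)$ with
\begin{equation}\label{expand}
\ell=y+\tfrac12S+o_1(\sD)S,\qquad\sD\theta=y+o_2(\sD)S.
\end{equation}

\subsection{Rational curves in $\mj$ and $\mz$.}
Let $I_{n,k}\in\Cor(\mz)$ be the two-point class of genus zero maps of degree $(n,k)$ to the fibers of $\sigma$. The next two propositions are proved in \S\ref{appB}.

\begin{prop}\label{GW}
\begin{enumerate}
\item Let $k\neq0$. Then $I_{n,k}=\frac1{|k|}S_{n/k}$ if $k|n$, and $I_{n,k}=0$ otherwise.
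\item $I_n$ is represented by an extremal cycle $V_n$ over a thin subset of the discriminant, such that
\[I_{n,0}=\widetilde V_n-\sum_{mk=n}\frac1kT_m.\]
Here $\widetilde V_n$ is the closure of $\mc^{sm}\times_BV_n$ in $\mz\times_\mc\mz$.
\end{enumerate}
\end{prop}

\begin{prop}\label{lines}
$I_1=\hbar\cap\Lambda$.
\end{prop}

Let $u$ record the $\ell$-degree, and put $I:=\sum_{n\geq1}nI_{n,0}q^n$. By Proposition \ref{GW} (1), the quantum multiplications on $\mz$ are
\begin{align}
\ell*_\mz&=\ell+\frac u{1-u}S+\sum_{m,k\geq1}q^{mk}\big(u^kS_m-u^{-k}S_{-m}\big),\label{qell}\\
\theta*_\mz&=\theta+I+\sum_{m,k\geq1}mq^{mk}\big(u^kS_m+u^{-k}S_{-m}\big).\label{qtheta}
\end{align}

\begin{coro}\label{compat}
We have $\sD I=0$. Both $p^*$ and $p_*$ intertwine $\theta*_\mz|_{u=1}$ with the operator $\theta*=\theta+\sum nI_nq^n$ on $\mj$.
\end{coro}
\begin{proof}
The classes $[\tau^N,\widetilde V_n]$, $\widetilde V_np^*-p^*V_n$ and $p_*\widetilde V_n-V_np_*$ are extremal over a thin set. They vanish over $\mc^{sm}$, the first because $V_n$ is $\Pic^0$-invariant. So they vanish. Now apply Lemma \ref{flop} (2) and (3).
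\end{proof}

\section{Proof of the main result.}
\subsection{The $sl_2$-triple.}\label{triple}
For $N|n$ the operator $P_n(\xi)=\br{\xi\ee^{n\partial}}$ is a polynomial in $n$. By Lemma \ref{hecke} (3) the same is true on $\mz$. So the coefficients
\[f:=\tfrac12\br{\partial^2},\qquad\gamma_0:=\br\partial,\qquad\gamma_1:=\br{a\partial}\]
are defined on both spaces. On both spaces we put
\[h:=[\theta,f],\qquad\sF:=[-,f],\qquad\sH:=[h,-].\]
The derivations $\sF$ and $\sH$ commute with $\br-$. We say that $X$ has \emph{weight} $j$ if $\sH X=jX$. By Lemma \ref{hecke} (1), $\sF$ kills $\partial$, $S$, $\zeta$ and the $\gamma_i$. The coefficient of $n^2$ in Lemma \ref{hecke} (2) gives
\[\sF\ell=\partial':=\partial-a\gamma_0-\gamma_1.\]

\begin{lemma}\label{gamma}
$\gamma_0=\gamma_1=0$.
\end{lemma}
\begin{proof}
Let $\xi$ be $1$ or $a$. By Lemma \ref{flop} (3), $\br{\xi\sD^jS}=0$ if $j$ is zero or odd. So $\br{\xi\sD\theta}=\br{\xi\ell}=0$ by (\ref{expand}) and (\ref{push}). This says that the $\gamma_i$ commute with $\theta$ on $\mj$.

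On $\mz$ we have $\sH\partial=-\sF\sD\theta=-\partial'$. Hence on $\mj$ we have $[h,f]=-\br{\partial\partial'}=-2f+2\gamma_0\gamma_1$. So $f':=f-\gamma_0\gamma_1$ satisfies
\[[\theta,f']=h,\qquad[h,f']=-2f'.\]
Next, by (\ref{push}), (\ref{rel}) and (\ref{expand}),
\[h=-\br{\partial\,\sD\theta}+\tfrac12\br{\sD^2\theta}=-\br{\partial\ell}+g+X,\]
where $X$ is a linear combination of the $\br{\partial^iS\partial^j}$. Expand $\partial^i=(\partial'+a\gamma_0+\gamma_1)^i$. The terms without $\partial'$ vanish by Lemma \ref{flop} (3). So $X=\br{\partial'X'}=\sF\br{\ell X'}$ for some $X'$ with $\sF X'=0$. Since $X$ commutes with $f$, it is nilpotent by the Kleinecke--Shirokov lemma. It also commutes with the $\gamma_i$.

We have $\theta o=0$ and $\ell p^*o=0$. So $v=\gamma_io$ satisfies $\theta v=0$ and $hv=(g+X)v$. Therefore
\[\theta f'^kv=k(g-k+1+X)f'^{k-1}v.\]
The factor on the right is invertible for $1\leq k\leq g$. So $v=0$ as soon as $f'^gv=0$. On the component of degree $0$, the correspondence $f'^g$ is a multiple of $\rho^*\rho_*$ for dimension reasons. Finally $\rho_*v=0$, because $\rho_*P_n(\xi)o=\pi_*\xi$ does not depend on $n$. Thus $\gamma_io=0$, and we conclude by Lemma \ref{hecke} (3).
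\end{proof}

\begin{prop}\label{sl2}
We have $\sF\ell=\sF y=\partial$, and $\partial$, $S$, $y$ have weights $-1$, $0$, $1$. On $\mj$ the correspondences
\[e:=-\tfrac12\br{y^2},\qquad h=-\tfrac12\br{y\partial+\partial y},\qquad f=\tfrac12\br{\partial^2}\]
satisfy Theorem \ref{main} (1).
\end{prop}
\begin{proof}
By Lemma \ref{gamma} we have $\sF\ell=\sF y=\partial$ and $\sH\partial=-\partial$. Hence $[\sH,\sD]=-\sD$. Since $\theta$ and $\ell$ commute,
\[\sH(\ell+\kappa)=-[\theta,\sF\ell]=\sD\theta=\frac{\sD}{\ee^\sD-1}(\ell+\kappa).\]
Write $y=\chi(\sD)(\ell+\kappa)$ with $\chi(\alpha)=(1-\ee^{-\alpha})/\alpha$. The identity $\alpha\chi/(\ee^\alpha-1)-\alpha\chi'=\chi$ gives $\sH y=y$. Then $S=\sD y-2\kappa$ has weight $0$.

It follows that $e$ and $f$ have weights $2$ and $-2$. The element $h=-\frac12\br{\sD\theta\,\partial+\partial\,\sD\theta}$ has weight zero, so by (\ref{expand}) it equals $-\frac12\br{y\partial+\partial y}=[e,f]$. Thus we have an $sl_2$-triple. As $e$ is nilpotent and $f^{g+1}=0$, the element $h$ is semisimple with integer eigenvalues in $[-g,g]$.

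On a smooth fiber, $f$ is the Pontryagin product with the class of the curve. So there we get the classical Lefschetz triple, and $h$ acts on $H^i$ by $i-g$ (\cite{Kun,Pol}). Whenever $\mj$ is smooth, every simple summand of $R\rho_*\bq$ has support $B$ (\cite{MS,MY}). Hence the summand on which $h=i-g$ lies in the $i$-th perverse degree.
\end{proof}

\subsection{Components of weight zero.}\label{zero}
Let $M_\bullet$ be the monodromy filtration of $\sF$, centered at $0$, on $\Cor(\mj)$ and on $\Cor(\mz)$. It is compatible with products and with $\br-$, and $\ker\sF^{k+1}\subset M_k$ (\cite[\S1.6]{Del}). We have $\ell\in M_1$ and so $\partial\in M_{-1}$. On $\Cor(\mj)$, the space $M_k$ is the sum of the weight spaces of weights at most $k$.

\begin{lemma}\label{wt0}
The component of weight zero of $\theta\in\Cor(\mj)$ is $\Delta/24$.
\end{lemma}
\begin{proof}
Substitute (\ref{expand}) in $\theta=-\frac12\br{\ell^2}$, and use $p_*S=0=Sp^*$. The component of weight zero is
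\[-\tfrac1{24}\br{y\,\sD S+\sD S\,y}=\tfrac1{24}\br{yS\partial-\partial Sy}.\]

Let $R\in CH^2(\mz)$ be the class of the closure of the union of the $p$-lines. This locus is contracted by $p$, and $p'$ maps it birationally onto the preimage of the discriminant. So $\br R=0$ and $\br{\tau^{-1}R\tau}=\Delta$. Conjugating by $\zeta$, we get $\br{\ee^{-\partial}R\ee^\partial}=\Delta$. Since $\ell$ has degree one on a $p$-line, $Rp^*=S\ell p^*$ and $p_*R=p_*\ell S$. Therefore
\[\Delta=\br{(\ee^{-\partial}-1)S\ell}+\br{\ell S(\ee^\partial-1)}+\br{(\ee^{-\partial}-1)R(\ee^\partial-1)}.\]
By Lemma \ref{hecke} (4), $\sF R$ is extremal over $\Sigma$, and so $\sF^2R=0$. Hence the last term lies in $M_{-1}$. Taking components of weight zero gives $\Delta=\br{yS\partial-\partial Sy}$.
\end{proof}

\begin{lemma}\label{neg}
We have $\sF I_n=0$, and $I_n$ has only components of negative weight.
\end{lemma}
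\begin{proof}
Let $V$ be a component of the cycle $V_n$. Then $\sF V=0$ by Lemma \ref{hecke} (4). By the proof of Lemma \ref{dim}, a general fiber of $V$ over its image in $B$ has dimension $g+\delta$, with $\delta\geq1$. So a general point of $V$ is a pair $(L,L')$ of line bundles. For fixed $L$, the bundles $L'$ fill dense subsets of orbits of the $\delta$-dimensional group $\ker(\Pic C_b\to\Pic\widetilde C)$. This group contains every $\G_x$.

Let $V'\subset\mz\times_\mc\mz$ be the closure of the set of pairs
\[(\fm_xL\subset L,\quad L'\subset\fm_x^{-1}L'),\]
where $(L,L')$ is general in $V$ and $x$ is a singular point. It lies over $\Sigma$ and over a thin set, and it is extremal. So $\sF V'=0$. The sheaf $\fm_x^{-1}L'$ is constant on $\G_x$-orbits, so $\br{V'}=0$. On the other hand $\br{\tau^{-1}V'}=p'_*V'p^*=cV$ with $c>0$. Hence $cV=\zeta^{-1}\br{(\ee^{-\partial}-1)V'}\in M_{-1}$.
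\end{proof}

\subsection{The main result.}\label{proof}
We need two classical series:
\begin{align*}
\Phi(\alpha)&=\frac1{1-\ee^{-\alpha}}+\frac u{1-u}+\sum_{m,k\geq1}q^{mk}\big(u^k\ee^{-m\alpha}-u^{-k}\ee^{m\alpha}\big),\\
\wp(\alpha)&=\frac1{12}+\frac1{4\sinh^2(\alpha/2)}+\sum_{m,k\geq1}mq^{mk}\big(\ee^{m\alpha}-2+\ee^{-m\alpha}\big).
\end{align*}
For $u=\ee^{-z}$ the first is the Kronecker function $\vartheta'(0)\vartheta(z+\alpha)/\big(\vartheta(z)\vartheta(\alpha)\big)$, see \cite[\S3]{Zag}. The second is the Weierstrass function. We have
\[U(\alpha):=\wp(\alpha)-\frac1{\alpha^2}=2\sum_{k\geq4}G_k\frac{\alpha^{k-2}}{(k-2)!},\]
and the two functions satisfy the equation (\cite{Kri})
\begin{equation}\label{calogero}
\Phi(\alpha)\Phi'(\beta)-\Phi'(\alpha)\Phi(\beta)=\Phi(\alpha+\beta)\big(\wp(\alpha)-\wp(\beta)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Proposition \ref{sl2}. We say that a series of correspondences has \emph{type} $j$ if it equals $\sum_{k\geq4}G_kX_k$ with $X_k$ of weight $j-k$. For instance $U(\sD)S$ has type $2$.

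\emph{Step 1.} By (\ref{rel}), (\ref{qell}) and (\ref{qtheta}) we have, modulo scalar multiples of the central element $\kappa$,
\[\ell*_\mz\equiv\sD^2\Phi(\sD)E,\qquad\theta*_\mz\equiv-\sD^2\Phi'(\sD)E+I.\]
For a power series $\chi=\sum\chi_{ij}\alpha^i\beta^j$ put $\{\chi\}:=\sum\chi_{ij}\,\sD^iE\cdot\sD^jE$. Then $\sD\{\chi\}=\{(\alpha+\beta)\chi\}$. The two quantum multiplications commute, and $\sD I=0$. So by (\ref{calogero})
\begin{align*}
\sD\Phi(\sD)[y,I]&=\big\{\alpha^2\beta^2\big(\Phi(\alpha)\Phi'(\beta)-\Phi'(\alpha)\Phi(\beta)\big)\big\}\\
&=\sD\Phi(\sD)\Big\{\alpha^2\beta^2\,\frac{\wp(\alpha)-\wp(\beta)}{\alpha+\beta}\Big\}.
\end{align*}
The power series $\sD\Phi(\sD)$ has constant term $1$, so we may cancel it. The polar part of $\wp$ contributes $\{\beta-\alpha\}=-[y,E]$. Hence
\[[y,E+I]=\Big\{\alpha^2\beta^2\,\frac{U(\alpha)-U(\beta)}{\alpha+\beta}\Big\}.\]
For $i\geq1$ the element $\sD^iE$ has weight $2-i$. Therefore $[y,E+I]$ has type $3$.

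\emph{Step 2.} Put $\Xi:=E+I+U(\sD)S-\kappa/6$. We have
\[\theta=E+\Big(\frac1{4\sinh^2(\sD/2)}-\frac1{\sD^2}\Big)(S+2\kappa).\]
Together with (\ref{qtheta}), this shows that $\theta*_\mz|_{u=1}-\Xi$ is a scalar series times $S$. By Corollary \ref{compat} and Lemma \ref{flop} (3), both $p^*$ and $p_*$ intertwine $\Xi$ with $\theta*$. Therefore
\[[h,\theta*]=-\tfrac12\br{[y\partial+\partial y,\Xi]}.\]
By Step 1, $[y,\Xi]$ has type $3$. Also $[\partial,\Xi]-y=\sD U(\sD)S$ has type $1$. So $[y\partial+\partial y,\Xi]-2y^2$ has type $2$, and we can write
\[[h,\theta*]=2e+\sum_{k\geq4}(2-k)G_kA_k\]
with $A_k$ of weight $2-k$. All weights in $\Cor(\mj)$ are at least $-2g$, so $A_k=0$ for $k>2g+2$.

\emph{Step 3.} By Step 2, $\theta*-e-\sum G_kA_k$ is the component of weight zero of $\theta*$. By Lemmas \ref{wt0} and \ref{neg} it equals $\Delta/24$. This proves (3). The coefficient of $q$ gives $\sum A_k=I_1$. So (2) follows from Proposition \ref{lines} and Lemma \ref{neg}.
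\end{proof}

\begin{proof}[Proof of Corollary \ref{coro1}]
If $\hbar\cap\Lambda$ acts by zero, so do its weight components $A_k$. Then $\Theta$ acts as $e$, and $W_j$ is the sum of the eigenspaces $h=i-g$ with $i\geq2g-j$. This is opposite to the perverse filtration.

Conversely, assume that the filtrations are opposite. Let $h'$ act by $i-g$ on $P_{\leq i}\cap W_{2g-i}$. Then $[h',\Theta]=2\Theta$, and $h'=h+\sum_{j\geq1}X_j$ with $X_j$ of weight $-j$. Write $\Theta=e+\sum_j\Theta_j$ with $\Theta_j$ of weight $2-j$. Suppose that $j$ is minimal with $X_j\neq0$ or $\Theta_j\neq0$. Comparing terms of weight $2-j$ gives $[X_j,e]=j\Theta_j$. Now $\Theta_j\in\ker\ad f$, and this kernel meets the image of $\ad e$ in zero. Also $\ad e$ is injective in negative weights. So $\Theta_j=X_j=0$, a contradiction. Since $\mathrm B_k\neq0$, every $A_k$ acts by zero.

Finally $\Sigma$ is finite over $B$, so $\det\mathcal T$ is trivial over a Zariski neighborhood of any point of $B$.
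\end{proof}

\begin{proof}[Proof of Corollary \ref{coro2}]
A symplectic form gives a surjective cosection on every space of non-constant stable maps \cite{KL}, so $I_1=0$. In both cases we get $A_k=0$ for all $k$, and hence $\Theta=e$. The rest is the representation theory of $sl_2$.
\end{proof}

\appendix
\section{A review of correspondences and virtual classes.}\label{appA}
\subsection{Relative correspondences.}
Let $X\to T$ be projective with $X$ smooth. The group $CH_*(X\times_TX)$ is a ring under composition, which is defined by the refined Gysin map of the diagonal of $X$. It acts on the derived direct image of $\bq_X$ \cite{CH}. Our correspondences act from the first factor to the second, and a class of dimension $\dim X-k$ has degree $k$. If the fibers have dimension $g$, all classes of degree less than $-g$ vanish. The ring also acts on the Chow groups of any base change of $X\times_TX$, compatibly with proper pushforward and flat pullback.

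\subsection{Two-point classes.}
Let $X\to T$ be $\mj\to B$ or $\mz\to\mc$. Outside codimension two, $X$ is a torsor under a group scheme over $T$, so its canonical bundle has degree zero on curves in fibers. Hence the space of two-pointed genus zero maps to fibers has virtual dimension $\dim X-1$. It is proper over $X\times_TX$, with admissible image. The divisor and splitting axioms hold for virtual classes in Chow groups \cite{Beh}. Pulling back the relation among the boundary points of $\overline M_{0,4}$ shows that quantum multiplications by divisors commute as relative correspondences.

Every family as in the introduction is pulled back from a versal one. Indeed, embed it in $\p^r\times B$ by a high multiple of $a$. Then $B$ maps to the Hilbert scheme of integral locally planar curves with $H^1(\mo(1))=0$, which is smooth and carries a versal family. The Gysin pullback along this map respects composition. It also respects virtual classes (\cite[Proposition 5.10]{BF}). So the identities in Theorem \ref{main} pass to the given family. The last paragraph of the proof of Proposition \ref{sl2} and the proofs of Corollaries \ref{coro1} and \ref{coro2} apply to it directly.

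\subsection{Cosections.}
We recall the construction of Kiem--Li \cite{KL}. Let $\mm$ have a perfect obstruction theory, with virtual cone $\mathfrak C$ in a vector bundle $\mathcal E$. Let $\eta$ be a surjection from the obstruction sheaf to a line bundle $\mathcal L$, defined over an open set $\mathcal U$. Then $\mathfrak C|_{\mathcal U}$ lies set-theoretically in $\ker\eta$; this is a local statement. Blow up so that $\eta$ becomes a surjection $\mathcal E\to\mathcal L(-D)$. Let $\xi$ be the intersection of the strict transform of $\mathfrak C$ with the zero section of the kernel. Let $\mathfrak C_0$ be the part of $\mathfrak C$ over $\mm\setminus\mathcal U$. Omitting pushforwards,
\begin{equation}\label{KL}
[\mm]^{vir}=c_1(\mathcal L)\cap\xi+[\mm]_{loc},\qquad[\mm]_{loc}:=-D\cap\xi+0^!_{\mathcal E}[\mathfrak C_0].
\end{equation}
The \emph{localized class} $[\mm]_{loc}$ lives on $\mm\setminus\mathcal U$ and does not depend on the choices. It uses only the restriction of $\eta$ to $\mathcal U_{red}$. It commutes with smooth base change, and its homology class can be computed on analytic open sets. The class $\xi|_{\mathcal U}$ is the reduced virtual class.

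A holomorphic two-form on $X$ gives a cosection on the space of stable maps $\varphi:Q\to X$. It is Serre dual to the section of $\varphi^*\Omega_X\otimes\omega_Q$ obtained by contracting the form with $d\varphi$.

On the resolution of an $A_n$ singularity, the reduced genus zero invariant of a class $\beta$ is
\begin{equation}\label{An}
r_\beta=\begin{cases}k^{-3}&\text{if $\beta$ is $k$ times a positive root},\\0&\text{otherwise}.\end{cases}
\end{equation}
The equivariant invariant is $\epsilon r_\beta$, where $\epsilon$ is the equivariant first Chern class of the surface \cite{Mau}.

\section{Proofs of Propositions \ref{GW} and \ref{lines}.}\label{appB}
For $x\in\Sigma$ define a line $\mathcal N_x$ by the exact sequence
\[0\to\mathcal T_x\to T_x\mc\to T_bB\to\mathcal N_x\to0.\]
The fiber of $\omega_\pi$ at $x$ is dual to $\fm_x^{-1}/\mo=\operatorname{Lie}\G_x$. Taking determinants gives
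\begin{equation}\label{adj}
\det\mathcal T_x^\vee=\mathcal N_x^\vee\otimes(\operatorname{Lie}\G_x)^\vee.
\end{equation}
At a node this line is spanned by $ds\otimes d\log w$, in the coordinates of \S\ref{flopsec}.

\begin{proof}[Proof of Proposition \ref{GW}]
\emph{Step 1.} We construct a cosection over nodal curves. Genus zero maps lift to the coverings of \S\ref{flopsec}, with the same obstruction theory. The symplectic form $ds\wedge d\log w$ on the factor $\X$ of a node gives a cosection for maps to $\mj$. Its pullback gives one for maps to $\mz$. The dual section is $\pm ds\otimes d\log(w\circ\varphi)$ on each component of the source which moves in this factor, where $w$ is the toric coordinate on the image line. It is zero on the other components. So on the reduced moduli space the cosection depends only on the element $ds\otimes d\log w$ of (\ref{adj}). It is holomorphic with constructible graph, hence algebraic. It is nonzero when $\varphi$ moves in this factor, unless $\varphi$ maps to the fiber of $\sigma$ over the node itself.

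Choose a rational section $\eta$ of $\det\mathcal T^\vee$ which is regular and nonzero over the generic points of all strata. Let $B'$ be the union of the non-nodal locus and the image of the divisor of $\eta$. It is a thin subset of the discriminant. Over $B\setminus B'$, we sum the cosections attached to $\eta(x)$ over all nodes $x$. There is no cancellation, since the forms $ds$ of different nodes are independent.

\emph{Step 2.} For $\mj$ this cosection is surjective over $B\setminus B'$. So the localized class pushes forward to an extremal cycle $V_n$ over $B'$, which represents $I_n$.

For $\mz$ the localized class pushes forward to an admissible class over $\pi^{-1}(B')\cup\Sigma$. By Lemma \ref{dim} it is again a well defined cycle. Over $\mc^{sm}$ everything comes from $\mj$ by smooth base change. So the components which do not lie over $\Sigma$ give $\widetilde V_n$ if $k=0$, and nothing if $k\neq0$. The components over $\Sigma$ do not lie over $B'$, so we can compute them on $\Y\times\X^{\delta-1}$.

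The cosection is surjective at maps which move in one of the factors $\X$. So only maps to $\Y$ contribute. Let $\beta$ be a curve class on $\Y$, and let $n_\beta$ be the degree of the localized class of $\mm=\overline M_{0,0}(\Y,\beta)$. By the divisor axiom, $\beta$ contributes $n_\beta\,\beta\times\beta$. In view of (\ref{An}), it remains to prove
\[n_\beta=r_\beta\ \text{ if }\ell\cdot\beta\neq0,\qquad n_\beta=-r_\beta\ \text{ if }\ell\cdot\beta=0.\]

\emph{Step 3.} The function $c=x_+-x_-$ makes $\Y$ a family of smooth surfaces $\Y_c$. The surface $\Y_0$ contains the central chain as a chain of $(-2)$-curves, and each finite part of it has an $A_n$ resolution as a neighborhood. Let $\bc^*$ act torically, scaling $x_+$ and $x_-$ with weight one. Let $\epsilon$ be the equivariant class of $\Y_0$ in $\Y$. It is also the first Chern class of $\Y_0$, because $dx_+\wedge d\log w$ is a symplectic form there. Restriction to $c=0$ gives $\epsilon\int[\mm]^{vir}=\epsilon r_\beta$. Hence the equivariant degree of $[\mm]^{vir}$ is $r_\beta$.

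If $\ell\cdot\beta\neq0$, then $\mm$ lies over the origin of $\bc^2$ and is compact. So $n_\beta=r_\beta$.

Let $\ell\cdot\beta=0$. Our cosection comes from $d(x_+x_-)\wedge d\log w$, which has weight two. So (\ref{KL}) gives $r_\beta=2\epsilon\int\xi+n_\beta$. The number $\epsilon\int\xi$ is the degree of $\xi$ over the $c$-line. This is the reduced invariant of $\Y_c$ in class $\beta$, for $c\neq0$. The surface $\Y_c$ contains two infinite chains, over $x_+=0$ and over $x_-=0$. Their positive roots specialize bijectively to the chains of $\ell$-degree zero. So $\epsilon\int\xi=r_\beta$ by (\ref{An}), and $n_\beta=-r_\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lines}]
\emph{Step 1.} Let $B^1\subset B$ be the open set of curves which are nodal or have $\delta\leq1$. Let $\mm$ be the space of unpointed maps $\varphi$ of degree one over $B^1$. Over a nodal curve these maps are the lines in a single factor $\X$. Over a curve with one cusp they are the fibers of the $\p^1$-bundle which normalizes the compactified Jacobian \cite{AK}. All of them are limits of closures of $\G_x$-orbits with $x$ a node. So $\mm$ has pure dimension $\dim\mj-2$, one more than its virtual dimension.

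We claim that $h^1(\varphi^*T\mj)\leq1$. Over a nodal curve this is clear from $\X$. At a cusp, $\mj\to B$ is locally the versal deformation of the cusp times a smooth factor. So the map $\varphi^*T\mj\to T_bB\otimes\mo_{\p^1}$ has a cokernel of length two, and its image has $h^1\leq1$. Its kernel is generically generated by the vector fields of $\Pic^0$, so it has $h^1=0$. This proves the claim. Hence $\mm$ is smooth, and its obstruction sheaf is a line bundle.

By (\ref{adj}), an element of $\det\mathcal T_x^\vee$ is the product of a covector on $B$ and an invariant form on the $\G_x$-orbit. This gives a rational section of $\varphi^*\Omega_\mj\otimes\omega$ on the universal line. It is regular over nodal curves by the previous proof, and it is regular on the open orbit of each cuspidal line. The remaining locus has codimension two, so it is regular everywhere. It is nonzero on each line. By Serre duality the obstruction bundle is $\det\mathcal T$. Thus $I_1=\hbar\cap\Lambda$ over $B^1$, as classes on the set $W$ of pairs which lie on a rational curve of degree one.

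\emph{Step 2.} The difference of the two classes is an extremal cycle on $W$ over the thin set $B\setminus B^1$, where $\delta\geq2$. If it is nonzero, then, as in Lemma \ref{neg}, some line bundle $L$ is joined by rational curves of degree one to a family of sheaves of dimension $\delta$. We show that this is impossible.

Let $\mathcal G$ on $C_b\times\p^1$ define a map of degree one. Normalize it to be trivial on $\{x\}\times\p^1$ for smooth $x$, and let $r$ be the projection to $C_b$. Then $\chi(\mathcal G(-1))=-1$. The sheaf $r_*\mathcal G(-1)$ is torsion free and generically zero, so it vanishes. Hence $R^1r_*\mathcal G(-1)=\bc_x$ for some point $x$. For each $z\in\p^1$ we get an exact sequence
\[0\to r_*\mathcal G\to\mathcal G_z\to\bc_x.\]
Since the map is not constant, the last arrow is surjective and $x$ is singular. If one $\mathcal G_z$ is $L$, then $r_*\mathcal G=\fm_xL$, and every $\mathcal G_{z'}$ lies between $\fm_xL$ and $\fm_x^{-1}L$. The quotient of these two sheaves has length two. So the sheaves joined to $L$ form a set of dimension one.
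\end{proof}

\end{document}
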